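\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, total={6.5in, 8.5in}]{geometry}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\A{{\mathcal A}}
\def\eps{\varepsilon}
\def\tr{\operatorname{tr}}
\newcommand{\claim}[2]{\medskip\noindent\underline{Claim #1:} #2\par\smallskip\noindent\underline{Proof:} }
\newcommand{\endclaim}{\hfill$\Diamond$\par\medskip}

\begin{document}

\title{Manifolds of positive Ricci curvature with prescribed\\ rational cohomology ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every $16$-connected closed manifold of signature zero has the rational cohomology ring of a closed manifold of positive Ricci curvature. In dimension $4k+3$ the latter can be chosen such that its moduli space of metrics of positive Ricci curvature has infinitely many connected components.
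\end{abstract}

\section{Introduction}

Which closed simply connected manifolds carry a metric of positive Ricci curvature ($Ric>0$ metric)? For positive scalar curvature this was settled in dimension $\geq 5$ by Gromov--Lawson \cite{GL80} and Stolz \cite{S92} by means of surgery. No further obstruction to $Ric>0$ is known for simply connected manifolds, but no surgery theorem of comparable scope is known either, and the available examples are special. Apart from those coming from group actions and from K\"ahler or Sasakian geometry, they are mostly built from fiber bundles by plumbing and connected sum \cite{SY91,W98,CW17,B19,R23}. This applies in particular to the manifolds which are known to have {\em infinitely many different geometries of positive Ricci curvature}, in the sense that their moduli space of $Ric>0$ metrics has infinitely many components. Such manifolds were found by Kreck--Stolz \cite{KS93}, Wraith \cite{W11} and Burdick \cite{B20}, among others, and recently in large numbers by Dessai \cite{D25}.

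Even the rational cohomology of $Ric>0$ manifolds is poorly understood. Sha and Yang \cite{SY91} showed that their Betti numbers are unbounded in a fixed dimension, unlike those of manifolds of nonnegative sectional curvature \cite{G81}. G.~and P.~H\"ohn \cite{HH26} showed that the $\hat A$-genus is the only obstruction in rational spin bordism. For the weaker Bakry--\'Emery condition there are local surgery results \cite{RT24}, see also \cite{L26}. None of this gives control over the multiplicative structure. We prove that this structure can be prescribed, given an amount of connectivity which does not depend on the dimension.

Let $\A$ be a rational Poincar\'e duality algebra of dimension $n>0$. We call $\A$ {\em hyperbolic} if $n$ is odd or if $\A^{n/2}$ has an isotropic subspace of half the dimension. This is automatic unless $n$ is divisible by four. For the cohomology ring of a closed oriented manifold it means that the signature vanishes.

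\begin{theoremA}
Let $\A$ be a hyperbolic rational Poincar\'e duality algebra of dimension $n$ with $\A^i=0$ for $0<i\leq 16$. Then there is a closed simply connected $n$-manifold $M$ of positive Ricci curvature with $H^*(M;\Q)\cong \A$. Moreover, $M$ can be chosen to be formal and stably parallelizable and to admit a core metric.
\end{theoremA}

In particular, every formal $16$-connected closed manifold of signature zero is rationally homotopy equivalent to a $Ric>0$ manifold. As an illustration, take any rational form of odd degree $j$, in any number of variables, which cannot be expressed in fewer variables. Then it is the cup product form on $H^{18}$ of a $Ric>0$ manifold of dimension $18j$ whose rational cohomology is generated by $H^{18}$.

Together with work of Burdick, Theorem A shows that manifolds with infinitely many geometries are just as plentiful.

\begin{theoremB}
Every rational Poincar\'e duality algebra $\A$ of dimension $4k+3$ with $\A^i=0$ for $0<i\leq 16$ is the cohomology ring of a closed simply connected manifold which admits infinitely many different geometries of positive Ricci curvature.
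\end{theoremB}

Behind these results is a surgery theorem. In contrast to \cite{SY91,W98,R23}, it makes no assumption on the geometry of the classes to be killed. It makes no curvature assumption on the manifold $P$ either.

\begin{theoremC}
Let $n\geq 34$ and let $P$ be a closed $4$-connected manifold of dimension $n-12$ which embeds in $\R^{n-6}$ with trivial normal bundle. Attach to $N=P\times S^{12}$ finitely many cells of dimensions between $6$ and $(n+1)/2$ in an arbitrary way. Then the resulting complex is homotopy equivalent, relative to $N$, to the trace of a sequence of surgeries on $N$ whose outcome admits a core metric.
\end{theoremC}

These theorems fall short of answering the question we started with. Theorem A does not prescribe the diffeomorphism type, and we do not know how to allow generators of low degree or nonzero signature. We have not tried to optimize the number $16$.

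\medskip
The proof of Theorem A has a geometric, a differential-topological and an algebraic part.

The geometric part concerns manifolds $\partial(X\times D^3)$ with their action of $SO(3)$. We show that invariant $Ric>0$ metrics survive the removal from $X$ of any neat submanifold of codimension $\geq 5$, and we keep track of the isotopy class of the metric on a totally geodesic hypersurface (Theorem \ref{removal}). The idea of paying for negative curvature by warping a small sphere is that of \cite{SY91}, and it is used in a local way in \cite{HNW25,RT24}. We combine it with a conformal change which is compensated by a weight, as in \cite{CMT23}.

The cohomology ring of $\partial(X\times D^3)$ is very special, so one action is not enough. In the second part we cut $P\times S^{12}$ along a hypersurface $Y$ which carries {\em two} commuting actions of $SO(3)$. One action extends over each side. The first is used to build the side which contains most of $P$. The second is used on the side which contains a skeleton of half the dimension, and it allows us to carry out arbitrary surgeries there. The two sides induce isotopic $Ric>0$ metrics on $Y$ and can therefore be glued, by the method of Perelman \cite{P97} and Burdick \cite{B20a}. This gives Theorem C.

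In the third part we use the derivation $x\mapsto |x|\,x$ of $\A$ to map some $P\times S^{12}$ with nonzero degree to the formal space with cohomology $\A$. Such derivations are familiar from the theory of positive weights \cite{BMSS98}. The kernel of the map is then removed by surgery.

Section \ref{sec core} recalls core metrics and gluing, and Section \ref{sec spun} introduces spun manifolds and states the geometric theorem. Section \ref{sec decomposition} describes the hypersurface $Y$. Theorem C is proved in Section \ref{sec surgery}, and Theorems A and B in Section \ref{sec AB}. The proof of the geometric theorem occupies Section \ref{sec proof}.

\section{Core metrics and gluing}\label{sec core}

Second fundamental forms are taken with respect to the outward normal. A boundary is {\em strictly convex} if its second fundamental form is positive definite.

\begin{definition}[\cite{B19}]
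A closed manifold admits a {\bf\em core metric} if the complement of an open disk has a $Ric>0$ metric whose boundary is round and strictly convex.
\end{definition}

Such a manifold admits a $Ric>0$ metric. We will use the following result.

\begin{theorem}[{\cite[Theorem D]{B20}, cf.~\cite[\S 7]{D25}}]\label{burdick}
A closed spin manifold of dimension $4k+3\geq 7$ with a core metric and vanishing rational Pontryagin classes admits infinitely many different geometries of positive Ricci curvature.
\end{theorem}

By a {\em reflection} we mean an involution whose fixed set, the {\em mirror}, is a separating hypersurface. Suppose a manifold comes with one reflection, or with two commuting reflections whose mirrors are transversal. We call a metric {\em positive} if it is invariant and has $Ric>0$ on the manifold, on the mirrors and on their intersection. All these submanifolds are totally geodesic.

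Recall that the Ricci tensor of $dt^2+g_t$ is
\begin{equation}\label{fermi}
Ric(g_t)-\tfrac12 g_t''-\tfrac12(\tr g_t'')\,dt^2+\mathcal Q,
\end{equation}
where $\mathcal Q$ is quadratic in $g_t'$, except for its mixed part, which is linear in the covariant derivative of $g_t'$ along the slices. We fix an even smooth function $\chi_1$ with $\chi_1(t)=|t|$ for $|t|\geq1$ and $\chi_1''>0$ on $(-1,1)$, and put $\chi_s(t)=s\chi_1(t/s)$.

The next lemma is essentially contained in \cite{P97,B20a}. We include the proof because of the additional statements.

\begin{lemma}\label{gluing}
Let $N_1,N_2$ be compact $n$-manifolds with $Ric>0$ and totally geodesic boundary $Y$. Let $\bar g_\theta$, $\theta\in[0,1]$, be a path of $Ric>0$ metrics on $Y$ from the boundary metric of $N_1$ to that of $N_2$. Then $N_1\cup_YN_2$ has a $Ric>0$ metric, and $N_1$ has a $Ric>0$ metric with strictly convex boundary homothetic to $\bar g_1$.

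The construction can be applied to compact families. If the data are positive with respect to a reflection, then so is the result, and on the mirror one obtains the result of the same construction.
\end{lemma}

\begin{proof}
In Fermi coordinates $dt^2+g_t$ at $\partial N_1$, multiply $g_t$ by a factor which equals $1-2\eps t$ near $t=0$ and $1$ outside a collar. For small $\eps$ this preserves $Ric>0$, and the principal curvatures of the boundary become $\eps$.

Next consider the neck $dt^2+\lambda^2t\,\bar g_{\theta(t)}$, $t\in[1,t_1]$. Here $\theta(t)$ runs from $0$ to $1$, is constant near the ends and satisfies $|t\theta'|+|t^2\theta''|\leq\mu$. The radial Ricci curvature is at least $(\frac{n-1}4-C\mu)t^{-2}$, the tangential ones are at least $c\lambda^{-2}t^{-1}-Ct^{-2}$, and the mixed terms are at most $C\mu\lambda^{-1}t^{-3/2}$. So the neck has $Ric>0$ for small $\lambda$ and $\mu$. Its principal curvatures are $-\frac12$ at $t=1$ and positive at $t=t_1$. Rescale $N_1$ and $N_2$ so that they fit to the two ends. If $\lambda<2\eps$, the sum of the second fundamental forms is positive definite at both junctions.

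Near a junction the metric is $dt^2+E_t-2|t|B_t$ with $E_t,B_t$ smooth and $B_0>0$. Replace $|t|$ by $\chi_s(t)$. By (\ref{fermi}), for $|t|\leq s$ the Ricci tensor is the sum of $\chi_s''(B_t+(\tr B_t)dt^2)\geq0$ and a term which stays bounded as $s\to0$. Where $|\chi_s'|$ is close to $1$, the latter is close to the Ricci tensor of one of the two sides. Elsewhere $\chi_s''\geq c/s$. Hence $Ric>0$ for small $s$. All estimates are uniform in compact families, and all formulas commute with restriction to a mirror.
\end{proof}

\section{Spun manifolds}\label{sec spun}

Let $G=SO(3)$. Let $X$ be a compact manifold whose boundary is divided into two parts, the {\em axis} $\partial_aX$ and the {\em face}, which meet along a corner. {\em Spinning} $X$ about its axis gives the $G$-manifold
$$S(X):=X\times S^2\cup\partial_aX\times D^3\subset\partial(X\times D^3)$$
with orbit space $X$. Its boundary is obtained by spinning the face. If no face is specified, the axis is all of $\partial X$.

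For a neat submanifold $L\subset X$ we write $X\setminus\nu L$ for the complement of an open tubular neighborhood, whose frontier is added to the axis. If $L$ is a disk, then $S(X\setminus \nu L)$ arises from $S(X)$ by surgery on the sphere $S(L)$.

\begin{theorem}\label{removal}
Let $\Gamma$ be a compact Lie group which acts on a compact manifold $X$ with empty face, and which contains in its center two reflections $\sigma,\tau$ with transversal mirrors. Suppose $S(X)$ has a $(G\times\Gamma)$-invariant positive metric. Let $L\subset X$ be a compact $\Gamma$-invariant neat submanifold of codimension $\geq5$. Suppose $L$ is disjoint from the mirror of $\tau$, and is either contained in or disjoint from the mirror of $\sigma$.

Then $S(X\setminus\nu L)$ has a $(G\times\Gamma)$-invariant positive metric. On each mirror disjoint from $L$, the new metric is joined to the old one by a path of positive metrics. If both mirrors are disjoint from $L$, these paths agree on their intersection. The same holds if only $\sigma$ is present.
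\end{theorem}

The proof is given in Section \ref{sec proof}. We will apply the theorem to the cocores of handles, using the following standard fact \cite{Wa71}.

\begin{lemma}\label{handles}
Let $V$ be a cobordism of dimension $\geq 9$ starting at $V_0$, which is a product along $\partial V_0$. If $V$ and $V_0$ are $4$-connected, then $V$ is built from $V_0$ by attaching handles of index $\geq5$.\qed
\end{lemma}

In our applications $V$ is the complement and $V_0$ the frontier of a $4$-connected domain in a disk or sphere. Up to collars, the domain will be a regular neighborhood of a polyhedron of codimension at least $10$. So $V$ and $V_0$ are $4$-connected by general position.

\section{A decomposition of $P\times S^{12}$}\label{sec decomposition}

Let $n\geq34$, $h:=\lfloor n/2\rfloor$, and let $P\subset\R^{n-6}$ be as in Theorem C. Fix a handle decomposition of $P$. Let $P_0\subset P$ consist of all handles of index $<n/2$ and, if $n$ is even, of some of the handles of index $h$. Let $U\subset\partial P_0$ be the union of the handles of index $\leq h-12$ in a handle decomposition of $\partial P_0$.

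We write $\R^{n-2}=\R^{n-6}\times\R\times\R^3$ and call the middle coordinate the {\em height}. Put $X=P\times D^{10}$, so that $N:=P\times S^{12}=S(X)$.

\begin{proposition}\label{position}
There are an embedding $X\subset\R^{n-2}$ and a compact domain $Q\subset\R^{n-6}\times(-\infty,0]$, with axis $Q_a:=Q\cap(\R^{n-6}\times\{0\})$, which have the following properties.
\begin{enumerate}
\item $X_0:=Q\times D^3$ is contained in $X$, and $X_0\cap\partial X=Q_a\times D^3$.
\item $Q_a$ is $4$-connected and is built from handles of index $\leq h$. The domain $Q$ is obtained from a collar on $Q_a$ by attaching handles of index between $10$ and $h-2$.
\item $N_0:=S(X_0)=S(Q)\times D^3\subset N$ deformation retracts to $P_0\times\{pt\}\cup U\times S^{12}$. It is $4$-connected, and $\pi_i(N,N_0)=0$ for $i<n/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
A tubular neighborhood of $P$ in $\R^{n-6}$ gives an open subset $P\times\R^{10}\subset\R^{n-2}$, where $\R^{10}=\R^6\times\R\times\R^3$. Let $D\subset\R^{10}$ be a smooth convex body of height $\leq0$ which contains the box $I=D^6\times[-1,0]\times D^3$, such that $I\cap\partial D$ is the top of the box. We start with the embedding $X=P\times D$.

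The manifold $U$ is stably parallelizable, and $2(h-12)<\dim U-3$. By the classification of stable thickenings \cite{Wa66}, $U=U'\times D^3$, where $U'$ has handles of index $\leq h-12$. Using a collar with coordinate $t$, we obtain coordinates $U'\times\R^3\times[0,\infty)$ on a part of $P\setminus\mathrm{int}\,P_0$. They extend over a slightly larger copy of $U'$. Define
$$X_0:=P_0\times I\,\cup\,U'\times E,\qquad E:=D^3\times\big([0,1]\times I\cup[1,2]\times D\big)\subset\mathbb H:=\R^3\times[0,\infty)\times\R^{10}.$$
With axis $X_0\cap\partial X$, the manifold $S(X_0)$ deformation retracts to $P_0\times\{pt\}\cup U\times S^{12}$. The part $P_0\times I$ is already in the position required in (1). It remains to move $E$.

The ball $E$ consists of a tube with a copy of $D^4\times D^{10}$ attached to its far end. It meets $\partial X$ in the top of the tube and in $D^4\times S^9$. Consider the $11$-dimensional subspace of $\mathbb H$ on which the last three coordinates vanish. In it, let $E'$ be the union of the tube $D^3\times[0,1]\times D^6\times[-1,0]$ and the lower half of a spherical shell centered at height zero. The half shell is a copy of $D^1\times D^{10}$, and we attach the far end of the tube to its outer boundary. Then $E'\times D^3$ has the same description as $E$, with the points of height zero in the role of $E\cap\partial X$. Hence there is a diffeomorphism $E\to E'\times D^3$ which respects these subsets and is the identity near $t=0$.

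Since $E$ can be shrunk into any neighborhood of $t=0$, this diffeomorphism is realized by a compactly supported isotopy of $\mathbb H$ which is fixed near $t=0$. Apply the isotopy in each fiber over $U'$, damp it out over the larger copy of $U'$, and replace $X$ and $X_0$ by their images. Then (1) holds with $Q=P_0\times D^6\times[-1,0]\cup U'\times E'$.

Now $Q_a$ is obtained from $P_0\times D^6$ by attaching the product of $U'$ with a $9$-handle. Similarly, $Q$ is obtained from a collar on $Q_a$ by attaching the product of $U'$ with a $10$-handle. Since $P_0$ is $4$-connected, this proves (2), and $N_0$ is $4$-connected for the same reason. Finally,
$$H_i(N,N_0)\cong H_i(P,P_0)\oplus H_{i-12}(P,U).$$
The first summand vanishes for $i<n/2$. The pair $(P_0,\partial P_0)$ has no handles of index $<n-12-h$, and $(\partial P_0,U)$ is $(h-12)$-connected. So the second summand vanishes for $i<n-h$, and the Hurewicz theorem gives (3).
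\end{proof}

\section{Proof of Theorem C}\label{sec surgery}

We keep the notation of the previous section. Put $\hat Q:=S(Q)$, so that $N_0=\hat Q\times D^3$. Put $N_1:=N\setminus\mathrm{int}\,N_0$ and $Y:=\partial N_0$. By Proposition \ref{position}.3, the attaching maps in Theorem C can be deformed successively into $N_0$ and the cells attached before. Therefore Theorem C follows from the next result.

\begin{theorem}\label{surgery}
Let $K$ be obtained from $N_0$ by attaching finitely many cells of dimensions between $6$ and $h+1$. Then there is a sequence of surgeries on $N$ with stably parallelizable trace $W$, such that $W\simeq N\cup_{N_0}K$ relative to $N$, and such that the outcome $M$ is simply connected and admits a core metric.
\end{theorem}

\begin{proof}
Spinning the lower half space gives $\R^{n-3}$, so $\hat Q\subset\R^{n-3}\subset\partial D^{n-2}$. The first claim is a relative version of Wall's embedding theorem \cite{Wa66}, and it has the same proof.

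\claim{1}{There is a domain $X_2\subset D^{n-2}$ with face $X_2\cap\partial D^{n-2}=\hat Q$, which is obtained from a collar on $\hat Q$ by attaching one handle for each cell of $(K,N_0)$, such that $X_2\simeq K$ relative to $\hat Q\simeq N_0$.}
Put $m=n-2\geq2h-2$. Let $X'$ be the domain constructed so far, $V_0$ its frontier and $V$ its complement. Suppose the next cell is attached along $\alpha\in\pi_i(X')$, $i\leq h$. The domain $X'$ is $4$-connected, and $(X',V_0)$ is $(m-h-2)$-connected by duality. By excision, $(V,V_0)$ is $5$-connected. Since $i+1\leq5+(m-h-2)$, the Blakers--Massey theorem shows that
$$\pi_{i+1}(V,V_0)\to\pi_{i+1}(D^m,X')\cong\pi_i(X')$$
is onto. By Hudson's theorem \cite{H72}, a map of $(D^q,S^{q-1})$ into a $(2q-m+1)$-connected pair consisting of an $m$-manifold and its boundary is homotopic to a smooth embedding, provided $q\leq m-3$ and $2m\geq3(q+1)$. For $q\leq h+1$ these inequalities hold and $2q-m+1\leq5$. So a preimage of $\alpha$ is represented by an embedded disk in $(V,V_0)$. We add a tubular neighborhood of this disk to $X'$.
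\endclaim

Put $N_2:=S(X_2)$. Then $\partial(X_2\times D^3)=N_0\cup_YN_2$, and
$$W:=N\times[0,1]\cup_{N_0}X_2\times D^3$$
is the trace of a sequence of surgeries from $N$ to $M:=N_1\cup_YN_2$. It has the required homotopy type. Viewed from $M$, its handles have index $\geq n-h$, so $M$ is simply connected. The two parts of $W$ embed in $\R^{n+1}$. The two resulting stable framings of $N_0$ both extend over the contractible manifold $\R^{n-3}\times\R^3\supset N_0$. So they agree, and $W$ is stably parallelizable.

We turn to the metric. Let $\Omega$ be a ball with $\partial\Omega=S^{n-5}=(\R^{n-6}\times\R)\cup\{\infty\}$. Suppose $\partial\Omega$ is divided into three domains $F,C_1,C_2$ which are the faces of a structure of manifold with corners on $\Omega$. Choose defining functions $\phi_i$ for the faces $C_i$ and put
$$B(F,C_1):=\{(x,y_1,y_2)\in\Omega\times\R^3\times\R^3\mid|y_1|^2=\phi_1(x),\ |y_2|^2=\phi_2(x)\}.$$
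This is an $n$-manifold with boundary, on which two copies $G_1,G_2$ of $G$ act by rotating $y_1$ and $y_2$. It is a spun manifold in two ways: one may spin $\Omega$ first about $C_1$ and then about $C_2$, or in the opposite order. Let $C_+$ be the upper hemisphere, and let $C:=Q_a\times[0,\eps]\subset C_+$ be a thin collar above $Q_a$. Both $B(Q,C_+)$ and $B(Q,C)$ have boundary $Y$.

By a positive metric on a manifold with boundary we mean a positive metric on its double, where $\sigma$ exchanges the two halves.

\claim{2}{$\bar N:=B(Q,C_+)$ has a $(G_1\times G_2)$-invariant positive metric.}
Let $F_0$ be a large half ball in the lower hemisphere which contains $Q$. Then $B(F_0,C_+)$ is a hemisphere with a linear action, and the round metric is positive.

By Lemma \ref{handles}, the equatorial disk of $F_0$ is obtained from $Q_a$ by attaching handles of index $\geq5$. Multiplying them by a collar of the equator, we obtain half handles attached to $Q$. Their union with $Q$ is a collar on a disk with handles of index between $10$ and $h-2$ attached. Lemma \ref{handles} applies again and shows that $F_0$ is obtained from this union by attaching handles of index $\geq5$.

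We remove these handles and half handles one by one, in reverse order, and assign each of them to $C_2$. Up to diffeomorphism, one such step removes from $\Omega$ a half tube around the cocore. Spinning the cocore about its intersection with $C_+$ gives a $G_1$-invariant neat submanifold $L$ of the orbit space of $G_2$. In the double, $L$ lies in the mirror and has codimension $\geq6$. So each step is covered by Theorem \ref{removal}, with $G=G_2$ and $\Gamma=G_1\times\langle\sigma\rangle$.
\endclaim

Let $\bar g$ be the metric on $Y$ induced by this metric on $\bar N$.

\claim{3}{$N_2$ has a positive metric whose boundary metric is joined to $\bar g$ by a path of $Ric>0$ metrics.}
The orbit space $\bar N/G_2$ is obtained by spinning $\Omega$ about $C_+$. It is the ball $D^{n-2}$, with face $\hat Q$. By Lemma \ref{handles}, this ball is obtained from $X_2$ by attaching handles of index $\geq5$ along the axis. Their cocores are disjoint from the face. We remove them by Theorem \ref{removal}, with $G=G_2$ and $\Gamma=\langle\sigma\rangle$.
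\endclaim

\claim{4}{The same is true for $N_1$.}
By Lemma \ref{handles}, $C_+$ is obtained from $C$ by attaching handles away from $Q$. Their cocores are $G_1$-fixed neat submanifolds of codimension $\geq8$ in the orbit space of $G_2$, and they are disjoint from the face. Removing them assigns the handles to $C_2$. By Theorem \ref{removal}, with $G=G_2$ and $\Gamma=G_1\times\langle\sigma\rangle$, the manifold $B(Q,C)$ has a $(G_1\times G_2)$-invariant positive metric whose boundary metric is joined to $\bar g$.

Now we change the group. Write $S^{n-2}=\Omega\times S^2\cup\partial\Omega\times D^3$, where the second part is a tubular neighborhood of $S^{n-5}$. Then
$$\bar X:=B(Q,C)/G_1=\Omega\times S^2\cup C_2\times D^3$$
is the closure of the complement of $(Q\cup C)\times D^3$ in $S^{n-2}$. For small $\eps$, Proposition \ref{position}.1 shows that $\bar X$ contains the closure $X_1$ of $X\setminus X_0$, and that both have the same face. Note that $S(X_1)=N_1$.

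The complement of $X_1$ in $\bar X$ is homotopy equivalent to $S^{n-2}\setminus P$. The axis of $X_1$ is the complement of $Q_a\times D^3$ in $P\times S^9$. Both are $4$-connected by general position. So $\bar X$ is obtained from $X_1$ by attaching handles of index $\geq5$ along the axis. We remove them by Theorem \ref{removal}, with $G=G_1$ and $\Gamma=\langle\sigma\rangle$.
\endclaim

By Claims 3 and 4 and Lemma \ref{gluing}, $M=N_1\cup_YN_2$ has a $Ric>0$ metric.

To obtain a core metric, choose a point $o\in Y$ which is fixed by $G_1\times G_2$. All handles in Claim 2 can be attached away from $o$, and those in Claims 3 and 4 are attached away from $Y$. In each of the closed manifolds to which we applied Theorem \ref{removal}, delete a small invariant ball around $o$ and form the double, with new reflection $\tau$. The first of these manifolds is again a sphere with a linear action. So the proofs of Claims 2--4 go through with both reflections present. Lemma \ref{gluing} then gives a positive metric on the double of $M\setminus\mathrm{int}\,D^n$.

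The metric on its mirror $S^{n-1}$ is obtained by applying Lemma \ref{gluing} to two disks $D_1,D_2$ and a path of metrics on their common boundary. By Theorem \ref{removal}, this path is the boundary of a path of positive metrics on the disk which leads from $D_1$, through the corresponding disk for $\bar N$, to $D_2$. The disk for $\bar N$ is in turn joined to the round hemisphere by a path of positive metrics. Hence the gluing data can be deformed to two round hemispheres and a constant path.

For these data the result has the form $dt^2+a(t)^2ds^2_{n-2}$ with $a$ concave. Linear interpolation of $a$, after rescaling, joins it to the round metric within $Ric>0$. Thus $M\setminus\mathrm{int}\,D^n$ has a $Ric>0$ metric with totally geodesic boundary, and the boundary metric is joined to the round one. By Lemma \ref{gluing}, $M$ admits a core metric.
\end{proof}

\section{Proof of Theorems A and B}\label{sec AB}

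In this section homology and cohomology have rational coefficients. We use standard facts of rational homotopy theory from \cite{FHT01}.

\begin{proof}[Proof of Theorem A]
If $\A=H^*(S^n)$, take $M=S^n$. Otherwise $n\geq34$. Let $Z$ be the simply connected formal rational space with cohomology $\A$, and let $\omega$ generate $\A^n$.

\claim{1}{There are a manifold $P$ as in Theorem C and a map $\varphi:N=P\times S^{12}\to Z$ with $\langle\varphi^*\omega,[N]\rangle\neq0$.}
Let $\bar\A$ be a copy of the ideal $\A^{>0}$ with degrees lowered by $12$. We write $\bar x\in\bar\A$ for the element corresponding to $x$. Make $\mathcal B:=\A\oplus\bar\A$ into a graded commutative algebra by $x\bar y=\overline{xy}$ and $\bar x\bar y=0$. Let $s$ generate $H^{12}(S^{12})$. Since $|xy|=|x|+|y|$, the formula
\begin{equation}\label{euler}
x\mapsto x+|x|\,\bar x\,s
\end{equation}
defines an algebra homomorphism $\A\to\mathcal B\otimes H^*(S^{12})$. It is induced by a map $Z'\times S^{12}\to Z$, where $Z'$ is the formal rational space with cohomology $\mathcal B$. Note that $Z'$ is $4$-connected.

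Choose a class in $H_{n-12}(Z')$ which vanishes on $\A^{n-12}$ but not on $\bar\omega$. The suspension $\Sigma^6(Z'_+)$ is rationally a wedge of spheres, so its rational Hurewicz homomorphism is onto. By the Pontryagin--Thom construction, a nonzero multiple of the class is represented by a map $\psi:P\to Z'$, where $P\subset\R^{n-6}$ is a closed framed submanifold of codimension $6$.

We make $P$ $4$-connected by ambient framed surgeries on spheres of dimension $i\leq4$. The required disks miss $P$ by general position, since $i+1<6$. The obstructions to extending the normal frames lie in vanishing homotopy groups of Stiefel manifolds, and $\psi$ extends over the traces because $\pi_i(Z')=0$.

Let $\varphi$ be the composition $P\times S^{12}\to Z'\times S^{12}\to Z$. By (\ref{euler}), $\langle\varphi^*\omega,[N]\rangle=\pm n\langle\psi^*\bar\omega,[P]\rangle\neq0$.
\endclaim

By Poincar\'e duality, $\varphi_*:H_i(N)\to H_i(Z)$ is onto. Its kernel $J_i$ satisfies $\dim J_i=\dim J_{n-i}$ and vanishes for $i\leq4$.

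\claim{2}{If $n=2h$, then $P_0$ can be chosen such that the image of $H_h(N_0)\to H_h(N)$ contains a subspace of $J_h$ of dimension $\frac12\dim J_h$.}
Let $\mathcal L\subset\A^h$ be isotropic of half the dimension, and let $\Lambda_1\subset H_h(P)$ be the annihilator of $\psi^*\mathcal L$. In the handle chain complex of $P$, the integral $h$-cycles whose class lies in $\Lambda_1$ form a direct summand. After handle slides, this summand is spanned by some of the $h$-handles. We include exactly these in $P_0$. Then $H_h(P_0)$ has image $\Lambda_1$ in $H_h(P)$.

The maps $H_{h-12}(U)\to H_{h-12}(\partial P_0)\to H_{h-12}(P\setminus\mathrm{int}\,P_0)$ are onto. By duality, the image $\Lambda_2$ of $H_{h-12}(U)$ in $H_{h-12}(P)$ is therefore the annihilator of $\Lambda_1$ under the intersection pairing. In other words, it is Poincar\'e dual to $\psi^*\mathcal L$. The image of $H_h(N_0)$ contains $\Lambda:=\Lambda_1\oplus(\Lambda_2\times[S^{12}])$, and $\dim\Lambda=b_h(P)=\frac12b_h(N)$.

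For $x,y\in\mathcal L$ we have $x\bar y=\overline{xy}=0$. So $\psi^*\bar y$ vanishes on $\Lambda_2$, and by (\ref{euler}) the class $\varphi^*y$ vanishes on $\Lambda$. Thus $\varphi_*\Lambda$ lies in the annihilator of $\mathcal L$, and
$$\dim(\Lambda\cap J_h)\geq\tfrac12b_h(N)-\tfrac12\dim\A^h=\tfrac12\dim J_h.$$
\endclaim

Put $J_i':=J_i$ for $i<n/2$ and $J_i':=0$ for $i>n/2$. For $i=n/2$ let $J_i'$ be the subspace given by Claim 2. Then
\begin{equation}\label{half}
\dim J_i'+\dim J_{n-i}'=\dim J_i\quad\text{for all }i.
\end{equation}

\claim{3}{There is a complex $K$ as in Theorem \ref{surgery} such that $\varphi$ extends over $N\cup_{N_0}K$, and such that $\partial:H_{i+1}(N\cup_{N_0}K,N)\to H_i(N)$ is injective with image $J_i'$ for all $i$.}
Suppose the cells of dimension $\leq i$ have been attached, where $5\leq i\leq h$. Call the result $K'$ and put $W':=N\cup_{N_0}K'$. The map $W'\to Z$ is onto in homology and bijective in degrees $<i$. In degree $i$ we have $H_i(W')=H_i(N)$, so the kernel is $J_i$. By the rational Hurewicz theorem, a nonzero multiple of any class in $J_i'$ is represented by some $\alpha\in\pi_i(W')$ which is trivial in $Z$.

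The pair $(W',K')$ has the same relative cells as $(N,N_0)$. If $i<n/2$, then $\alpha$ lifts to $K'$ by Proposition \ref{position}.3. If $i=n/2$, then $\pi_i(W',K')\otimes\Q\cong H_i(N,N_0)$, and a multiple of $\alpha$ lifts by Claim 2. We attach $(i+1)$-cells along such lifts for a basis of $J_i'$.
\endclaim

Let $W$ and $M$ be given by Theorem \ref{surgery}. By Claim 3, $b_i(W)=b_i(N)-\dim J_i'$. Under Poincar\'e--Lefschetz duality, the composition $H^i(W,M)\to H^i(W)\to H^i(N)$ corresponds up to sign to $\partial:H_{n+1-i}(W,N)\to H_{n-i}(N)$, which is injective. So the sequences
$$0\to H^i(W,M)\to H^i(W)\to H^i(M)\to0$$
are exact, and $\dim H^i(W,M)=\dim J_{n-i}'$. Together with (\ref{half}) this gives
$$b_i(M)=b_i(N)-\dim J_i=\dim\A^i.$$
Since $M$ and $N$ are homologous in $W$, the map $M\to W\to Z$ pulls $\omega$ back to a nonzero class. It is therefore injective in cohomology, and bijective by the count above. Hence $M\to Z$ is a rational homotopy equivalence. So $M$ is formal and $H^*(M)\cong\A$. The remaining assertions are part of Theorem \ref{surgery}.
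\end{proof}

\begin{proof}[Proof of Theorem B]
The manifold given by Theorem A has a core metric and is stably parallelizable. So Theorem \ref{burdick} applies.
\end{proof}

\section{Proof of Theorem \ref{removal}}\label{sec proof}

We call $X$, its mirrors and their intersection the {\em strata}. All choices below are made $\Gamma$-invariantly, and all constructions commute with restriction to the strata. Every inequality is required on each stratum. It is proved in the same way on all of them, unless we say otherwise.

The idea is to regard the radius of the orbits as a weight on $X$. A small power of this weight suffices to make the complement of a thin tube around $L$ strictly convex. Afterwards we close up along the new boundary with very small orbits.

\subsection{Invariant metrics}

The fixed set $\hat X$ of $SO(2)$ in $S(X)$ is the double of $X$. The invariant metrics on $S(X)$ are the warped products $g+\rho^2ds_2^2$ for which $(g,\rho)$ is {\em regular}. This means that, in Fermi coordinates $g=dt^2+g_t$ at $\partial X$, the family $g_t$ is even in $t$, and $\rho$ is odd in $t$ with $\partial_t\rho=1$ at $t=0$. In this case $\nabla^2\rho/\rho$ is smooth on $\hat X$. The Ricci tensor has no mixed part. Its horizontal part and its vertical eigenvalue are
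$$T(g,\rho)=Ric_g-2\,\frac{\nabla^2\rho}\rho,\qquad\mathcal V(g,\rho)=\frac{1-|d\rho|^2}{\rho^2}-\frac{\Delta\rho}\rho.$$
We use the notation $T(g,u)$ for any metric $g$ and any positive function $u$. If $\Theta$ is increasing, concave and homogeneous of degree one, then the chain rule shows that $T(g,\Theta(u_1,u_2))$ is at each point bounded below by a convex combination of $T(g,u_1)$ and $T(g,u_2)$.

Fix $\eta\in(0,1)$ and put $\kappa=1-\eta$. For a positive function $\gamma$ and $x\in[0,1]$ let
$$R_x:=Ric_g-2(1-\eta x)\frac{\nabla^2\rho}\rho-2\eta x\frac{\nabla^2\gamma}\gamma,\qquad\xi:=d\log(\rho/\gamma).$$
Then
\begin{equation}\label{TR}
T(g,\rho^\kappa\gamma^\eta)=R_1+2\kappa\eta\,\xi^2.
\end{equation}

\begin{definition}
A {\bf\em regular datum} is a regular pair $(g,\rho)$ together with an even positive function $\gamma$, such that $T(g,\rho^\kappa\gamma^\eta)>0$ in the interior of $X$, and such that $R_x$ is positive on $T\partial X$ for all $x\in[0,1]$.

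A {\bf\em convex datum} is a metric $g$ with strictly convex boundary together with a defining function $\phi$ of the boundary, such that $T(g,\phi^\kappa)>0$ in the interior of $X$.
\end{definition}

\subsection{From data to metrics}

The estimates in the next two lemmas are uniform in compact families.

\begin{lemma}\label{thin}
Let $(g,\rho,\gamma)$ be a regular datum, and put $\Psi:=\rho\,\big(1+\rho^2/(\delta\gamma)^2\big)^{-\eta/2}$. For all small $\delta>0$ the metric $g+\Psi^2ds_2^2$ has $Ric>0$.
\end{lemma}

\begin{proof}
The pair $(g,\Psi)$ is regular and $\Psi\leq\rho$. With $x=\rho^2/(\rho^2+\delta^2\gamma^2)$ one computes
\begin{equation}\label{psi}
d\log\Psi=(1-\eta x)\,d\log\rho+\eta x\,d\log\gamma,\qquad
\frac{\nabla^2\Psi}\Psi=(1-\eta x)\frac{\nabla^2\rho}\rho+\eta x\frac{\nabla^2\gamma}\gamma-q\,\xi^2,
\end{equation}
where $q=\eta x(1-\eta x)+2\eta x(1-x)\geq\kappa\eta x$. Hence
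$$T(g,\Psi)\geq R_x+2\kappa\eta\,\frac{(d\rho-\rho\,d\log\gamma)^2}{\rho^2+\delta^2\gamma^2}.$$
Near $\partial X$ the tensors $R_x$ are bounded, and they are uniformly positive on the kernel of $d\rho-\rho\,d\log\gamma$. So $T(g,\Psi)$ is uniformly positive where $\rho$ and $\delta$ are small.

In this region we also have $-\Delta\Psi/\Psi\geq c(\rho^2+\delta^2)^{-1}-C$. Since $|d\rho|=1+O(\rho^2)$, formula (\ref{psi}) gives
$$\frac{1-|d\Psi|^2}{\Psi^2}\geq\frac1{\rho^2}-\Big(\frac1\rho+C\rho+Cx\Big)^2\geq-C'\Big(1+\frac x\rho\Big)\geq-C''(\rho^2+\delta^2)^{-1/2}.$$
So $\mathcal V(g,\Psi)$ is uniformly positive there as well.

Away from a fixed neighborhood of $\partial X$ we have $x\to1$ and $\Psi\to0$ as $\delta\to0$. Therefore $T(g,\Psi)\to T(g,\rho^\kappa\gamma^\eta)>0$ and $\mathcal V(g,\Psi)\to\infty$.
\end{proof}

Now let $(g,\phi)$ be a convex datum. Choose a defining function $\rho$ which is odd in the Fermi coordinate $t$, with $\partial_t\rho=1$ at $t=0$. Define $\gamma$ by $\rho^\kappa\gamma^\eta=\phi^\kappa$. Extend $g_t$ and $\gamma$ smoothly to negative $t$ and write
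$$g_t=E_t-2tB_t,\qquad\gamma=\gamma_0+t\gamma_1,$$
with $E_t,B_t,\gamma_0,\gamma_1$ even in $t$. Here $B_0>0$ is the second fundamental form of the boundary.

\begin{lemma}\label{even}
For all small $s>0$, replacing these two factors $t$ by $\chi_s(t)$ yields a regular datum.
\end{lemma}

\begin{proof}
The new pair is regular, the new $\gamma$ is even, and nothing changes for $t\geq s$. For $0<t\leq s$ we have $0\leq\chi_s''\leq C/s$ and $\chi_s'/t\geq c/s$. By (\ref{fermi}), the tangential part of $Ric_g$ is $\chi_s''B_t+O(1)$. That of $-\nabla^2\rho/\rho$ is $(\chi_s'/t)B_t+O(1)$, and that of $\nabla^2\gamma/\gamma$ is $O(1)$. So the tangential part of $R_x$ is at least $c'/s-C$. Its mixed part is $O(1)$, and its normal part is $O(1/s)$. Finally $\xi=dt/t+O(1)$, so the term $\xi^2$ in (\ref{TR}) contributes at least $c''/s^2$ in the normal direction. Both conditions on a regular datum follow.
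\end{proof}

Thus a convex datum determines a $Ric>0$ metric on $S(X)$. Apart from the small parameters, the choices involved form convex sets. So a path of convex data gives a path of $Ric>0$ metrics. Here and below, a smoothly varying family of manifolds is identified with one of its members by a path of diffeomorphisms.

\begin{lemma}\label{convex}
Let $g$ have strictly convex boundary.
\begin{enumerate}
\item Every defining function $\phi$ satisfies $T(g,\phi^\kappa)>0$ near $\partial X$, uniformly in compact families.
\item If $T(g,u)>0$ on $X$ for some smooth $u>0$, then there is a convex datum $(g,\phi)$.
\item Any two convex data with the same metric $g$ are joined by a path of convex data.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $T(g,\phi^\kappa)=Ric_g+\frac{2\kappa}\phi\big(-\nabla^2\phi+\frac\eta\phi\,d\phi^2\big)$, and $-\nabla^2\phi>0$ on $T\partial X$. This proves (1).

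For (2), take any defining function $b$ and put $\phi^\kappa=\Theta(u,(\lambda b)^\kappa)$. Here $\Theta$ is an increasing, concave, homogeneous smoothing of the minimum, which agrees with the minimum if the ratio of its arguments lies outside $[\frac12,2]$. For large $\lambda$, the second argument matters only in the region where (1) applies, and $\phi=\lambda b$ near $\partial X$.

For (3), use the geometric means $\phi_0^{1-\theta}\phi_1^\theta$.
\end{proof}

We will also have to pass from regular pairs to convex data. Let $\zeta(t)$ be a fixed cut-off function, equal to $1$ near $t=0$.

\begin{lemma}\label{tilt}
Let $(g,\rho)$ be regular and let $\gamma$ be even. Let $\chi(t)$ be $t$, or $\chi_s(t)$ with $s$ small. Multiplying $g_t$ by $1-2\eps\zeta\chi$, with $\eps\geq0$ small, decreases $R_x$ by at most $C\eps$, where $C$ does not depend on $s$.
\end{lemma}

\begin{proof}
Where $\zeta=1$, formula (\ref{fermi}) shows that $Ric_g$ changes by a positive definite tensor times $\eps\chi''$, up to $O(\eps)$. The tensor $-\nabla^2\rho/\rho$ changes by $\eps\chi'(\partial_t\rho/\rho)g_t+O(\eps)$, and $\nabla^2\gamma/\gamma$ changes by $O(\eps)$. The leading terms are nonnegative. Elsewhere the perturbation is $O(\eps)$ in $C^2$.
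\end{proof}

\subsection{Removing a tube}

\begin{lemma}\label{drill}
Let $L$ be as in Theorem \ref{removal}. Suppose $(g,\rho)$ is regular and $R_1>0$ on $X$ for $\gamma=1$. Then $X\setminus\nu L$ carries a triple $(g',\rho',\gamma)$ with $R_1>0$ which has the following properties. It agrees with $(g,\rho,1)$ outside an arbitrarily small neighborhood of $L$. Along the old boundary, $(g',\rho')$ is regular and $\gamma$ is even. The frontier of the tube is strictly convex.
\end{lemma}

\begin{proof}
We work equivariantly on the closed manifold $S(X)$, with metric $\tilde g=g+\rho^2ds_2^2$. This takes care of regularity. Let $r$ be the distance to $S(L)$, let $c\geq5$ be the codimension of $L$, and put $m=\dim X$. With $f=-2\eta\log\gamma$ we have, on $\hat X$,
\begin{equation}\label{R1}
R_1=\kappa\,Ric_{\tilde g}|_{T\hat X}+\eta\,Ric_{\hat X}+\nabla^2f-\frac1{2\eta}df^2.
\end{equation}
Formulas which are affine in the dimension therefore apply to $R_1$ as if the dimension were $m+2\kappa$. If $L$ lies in the mirror of $\sigma$, we have to treat this stratum too. On it both the dimension and $c$ are lowered by one.

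\medskip\noindent
\underline{Step 1: A gain of order $r^{-2}$.} Let $\psi=-\eps\beta(r)\log r$, where $\beta$ is a cut-off function with small support which equals $1$ for $r\leq r_1$. Replace $\tilde g$ by $e^{2\psi}\tilde g$ and put $f=(m+2\kappa-2)\psi$. By the formula for a conformal change, $R_1$ changes by
$$-(\Delta_*\psi)\,g+O(|d\psi|^2)\quad\text{on }X,\qquad\nabla^2\psi-(\Delta_*\psi)\,g+O(|d\psi|^2)\quad\text{on the mirror}.$$
Here $\Delta_*=\Delta+2\kappa\langle d\log\rho,d\,\cdot\,\rangle$ is formed on the stratum in question. It is a convex combination of the Laplacians of the spun manifold and of the double. So $\Delta_*\log r=(c-2)r^{-2}+O(r^{-1})$ on $X$, with $c-3$ in place of $c-2$ on the mirror. Also $\nabla^2\log r\leq(r^{-2}+O(r^{-1}))g$.

Hence for $r\leq r_1$ both changes are at least $\big(\eps(c-4)r^{-2}-C\eps r^{-1}-C\eps^2r^{-2}\big)g$. Choose first $r_1$ and then $\eps$ small. Then $R_1>0$ off $L$, and $R_1\geq\frac\eps2r^{-2}g$ for $r\leq r_1$.

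\medskip\noindent
\underline{Step 2: The model.} Rescale the annulus $r\sim r_0$ to unit size and let $r_0\to0$. Up to a constant added to $f$, the metric and weight of Step 1 converge to
$$dt^2+a(t)^2g_{flat}+w(t)^2ds_b^2,\qquad a=\mathrm{const}\cdot t^{-\eps'},\quad w=(1-\eps)t,\quad f=-\mu\log t.$$
Here $t$ now denotes the radial arc length, and $\eps',\mu>0$. We have $b=c-1$ on $X$ and $b=c-2$ on the mirror. By Step 1 this model has $R_1>0$.

For arbitrary functions $a,w,f$ of $t$ put $A=a'/a$, $v=w'/w$, $l=\dim L+2\kappa$ and $H=lA+bv-f'$. The radial, flat and spherical eigenvalues of $R_1$ are
\begin{align*}
R_{rad}&=-l(A'+A^2)-b(v'+v^2)+f''-f'^2/(2\eta),\\
R_{flat}&=-A'-AH,\\
R_{sph}&=(b-1)/w^2-v'-vH.
\end{align*}
In the model, $t^2$ times each of them is a positive constant.

Multiply $w$ by a function which goes from $1$ to a constant $\lambda$ as $t$ decreases, and whose logarithm varies slowly in $\log t$. This increases the term $(b-1)/w^2$, and it changes $t^2$ times the remaining terms only slightly. So $R_1$ stays positive, no matter how small $\lambda>0$ is.

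Further inside, we rescale so that the next modification starts at $t=1$. On an interval $[t_0,1]\subset[\frac12,1]$ replace $v$ by $1/t-z$ and $f'$ by $-\mu/t-cz$. Here $z(t)\in[0,3]$ is decreasing, $z(t_0)=3$, and $z$ vanishes to infinite order at $t=1$. Then $H$ increases by $(c-b)z\geq0$. Since $A<0$, this increases $R_{flat}$. The eigenvalue $R_{rad}$ changes by at least $(c-b)|z'|-Cz$, where $C$ does not depend on $z$ or $\lambda$. We take $z=\mathrm{const}\cdot e^{-1/(1-t)}$ and $t_0$ so close to $1$ that $|z'|\geq Cz$.

Having fixed $z$, we choose $\lambda$ so small that $(b-1)/w^2$ dominates in $R_{sph}$. Then $R_1>0$ for $t\geq t_0$. At $t=t_0$ both $A$ and $v$ are negative, so the inner boundary is strictly convex.

\medskip\noindent
\underline{Step 3: Inserting the model.} In terms of $r$, Step 2 multiplies $w$ by a positive function $\Lambda(r)$ and adds a function $f_1(r)$ to the weight. Both are defined for $r\geq r_*>0$, and we may assume $\Lambda=1$ and $f_1=0$ near and beyond $r=1$. Identify a tube around $S(L)$ with the normal bundle by the exponential map of $\tilde g$. Let $\varpi$ be the round metric on the fibers of the unit normal bundle, extended by zero in the radial and horizontal directions. For $r\geq r_*r_0$ consider
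$$e^{2\psi}\Big(\tilde g+\big(\Lambda(r/r_0)^2-1\big)r^2\varpi\Big),\qquad f=(m+2\kappa-2)\psi+f_1(r/r_0).$$
These are $(G\times\Gamma)$-invariant, and they agree with the data of Step 1 for $r\geq r_0$. On the compact annulus $r_*r_0\leq r\leq r_0$ they converge smoothly, after rescaling and uniformly along $S(L)$, to the modified model as $r_0\to0$. By (\ref{R1}), so does $R_1$. Hence a small $r_0$ has the required properties.
\end{proof}

\subsection{Conclusion of the proof}

Let $g+\rho^2ds_2^2$ be the given positive metric on $S(X)$. Choose $\eta$ so small that, for $\gamma=1$,
\begin{equation}\label{eta}
R_x>0\quad\text{for all }x\in[0,1]\qquad\text{and}\qquad\mathcal V(g,\rho)>\eta\,|\Delta\rho/\rho|
\end{equation}
on all of $X$. Apply Lemma \ref{drill}, with a neighborhood of $L$ which misses all mirrors disjoint from $L$.

Next apply Lemma \ref{tilt} with $\chi=t$ and small $\eps>0$ along the old boundary. We obtain a metric $g^\eps$ for which both the old boundary and the frontier of the tube are strictly convex, and for which $R_1$ is still uniformly positive. By (\ref{TR}), the function $u=\rho'^\kappa\gamma^\eta$ satisfies $T(g^\eps,u)>0$.

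Pass to the subset $\{\rho'\geq s_0\}$ for a small $s_0>0$. Its two boundary faces are strictly convex and transversal. Round the corner between them by taking a concave smoothing of the minimum of two strictly concave defining functions. The result is a copy of $X\setminus\nu L$ with smooth strictly convex boundary, on which $u$ is smooth and positive. By Lemma \ref{convex}.2 it carries a convex datum $(g^\eps,\phi)$. Lemmas \ref{even} and \ref{thin} now give an invariant positive metric on $S(X\setminus\nu L)$.

It remains to compare this metric with the given one on the strata disjoint from $L$. On these strata $(g',\rho',\gamma)=(g,\rho,1)$ and no corner was rounded. We use three deformations, each performed simultaneously on all such strata.

First, by Lemma \ref{convex}.1 and continuity, $(g^\eps,\rho-s')$ is a convex datum on $\{\rho\geq s'\}$ for all $s'\in[0,s_0]$, provided $s_0$ was chosen small enough. By Lemma \ref{convex}.3, the datum $(g^\eps,\phi)$ is joined to $(g^\eps,\rho-s_0)$, and hence to $(g^\eps,\rho)$.

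Second, Lemma \ref{even} associates to $(g^\eps,\rho)$ the regular datum $\big(dt^2+(1-2\eps\zeta\chi_s)g_t,\rho,1\big)$. By (\ref{eta}) and Lemma \ref{tilt}, this remains a regular datum as $\eps$ decreases to zero. So we arrive at $(g,\rho,1)$.

Third, for this datum (\ref{psi}) gives
$$T(g,\Psi)\geq R_x,\qquad\mathcal V(g,\Psi)\geq\mathcal V(g,\rho)-\eta\,|\Delta\rho/\rho|.$$
By (\ref{eta}), the metric of Lemma \ref{thin} then has $Ric>0$ for every $\delta\in(0,\infty]$. For $\delta=\infty$ it is the given metric. This completes the proof of Theorem \ref{removal}.\qed

\end{document}
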